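\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{conj}[dfn]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[dfn]{Remark}
\newtheorem{claim}[dfn]{Claim}

\begin{document}
\title{Rational curves on Fano manifolds of large index}
\author{Claude}
\date{Autonomous unpublished manuscript}

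\begin{abstract}
Let $X$ be a complex Fano manifold of dimension $n\ge2$, index $r$ and coindex $c=n+1-r$.
When $r>n/2+1$, we show that $X$ carries exactly one dominant family of rational curves in each degree, and we deduce Geometric Manin's Conjecture for $X$.
When $c\ge 2$ and $r\ge c^2$, we show that the whole space of maps $\PP^1\to X$ of each degree is integral of the expected dimension.
The proofs use no classification, and the fundamental divisor is only assumed to be ample.
\end{abstract}
\maketitle

\section{Introduction}
The ground field is $\mathbb{C}$ unless we say otherwise.
Let $X$ be a Fano manifold of dimension $n\ge 2$.
Write $-K_X=rH$, where $r$ is the index and $H$ is the fundamental divisor, and let $c=n+1-r$ be the coindex.
Degrees of curves are measured by $H$, and a rational curve of degree $1$ is called a line.
Every component of the scheme $\Hom(\PP^1,X,d)$ of morphisms of degree $d$ has dimension at least $rd+n$.
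The basic questions are whether equality holds and how many components there are.

One expects simple answers when the index is large.
If $c\le 1$, then $X$ is a projective space or a quadric, and the results on homogeneous spaces apply.
The next two values of the coindex were treated by Okamura and by Jovinelly and Okamura.

\begin{thm}[\cite{Oka}, \cite{JO}]\label{known}
Suppose that $X$ has Picard rank $1$, and that either $c=2$ and $n\ge4$, or $c=3$ and $n\ge5$.
Then $\Hom(\PP^1,X,d)$ is irreducible of dimension $rd+n$ for every $d\ge1$.
\end{thm}

Both proofs go through a list, due to Fujita for $c=2$ and to Mukai for $c=3$.
Our purpose is to derive irreducibility from the size of the index alone, in arbitrary coindex.
We call a component of $\Hom(\PP^1,X,d)$ dominant if its curves sweep out a dense subset of $X$.

\begin{thm}\label{mainA}
Suppose that $r>n/2+1$, or equivalently that $r\ge c+2$.
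Then for every $d\ge1$ the scheme $\Hom(\PP^1,X,d)$ has exactly one dominant component.
It has dimension $rd+n$, and its evaluation map to $X$ has irreducible general fibers.
\end{thm}

The bound on $r$ is sharp: $\PP^m\times\PP^m$ has $r=n/2+1$ and has $d+1$ dominant components in degree $d$.
In Picard rank $1$ the statement fails for $r=(n+1)/2$, because multiple covers of lines on a cubic threefold form an additional dominant component.
Under a stronger inequality we also exclude all non-dominant components.

\begin{thm}\label{mainB}
Suppose that $c\ge2$ and $r\ge c^2$.
Then for every $d\ge1$ the scheme $\Hom(\PP^1,X,d)$ is an integral local complete intersection of dimension $rd+n$.
\end{thm}

Thus the conclusion of Theorem \ref{known} holds in every coindex $c\ge2$ as soon as $n\ge c^2+c-1$.
It also holds after reduction modulo almost all primes, with a set of excluded primes that does not depend on $d$ (Corollary \ref{modp}).
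We do not recover the cases of small dimension in Theorem \ref{known}, and we leave open whether non-dominant components can occur for $c+2\le r<c^2$.

As in the work of Harris, Roth and Starr \cite{HRS}, we reduce everything to lines.
However, the Kontsevich space can have components of excess dimension in our range (Remark \ref{kontsevich}), so we count dimensions in spaces of quasi-maps instead.
We degenerate $\PP^1$ to a chain of rational curves and follow a component of the space of quasi-maps to its limit.
By Grothendieck's connectedness theorem, the limit is connected in codimension one.
When $r\ge c+2$, this implies that a family of free curves breaks into two free curves of prescribed degrees in \emph{exactly one} way.
Uniqueness in degrees $2$ and $3$ then forces the lines through a general point to form an irreducible family, which gives Theorem \ref{mainA}.
This use of connectedness is in the spirit of Kalkbrener and Sturmfels \cite{KS}; for toric degenerations of quasi-maps to Grassmannians, see \cite{SS}.

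For Theorem \ref{mainB} we must also bound the lines through special points.
Given a large family of lines, we study the determinant of the normal sheaf of the variety it sweeps out, restricted to a cone of lines.
Yu \cite{Yu} uses the same setup for the de Jong--Debarre conjecture, and obtains positivity from the gradient of the equation of a hypersurface.
We have no equations, so we obtain positivity from the tangent directions of lines coming from general points of $X$.

The motivation for these questions is Geometric Manin's Conjecture, formulated by Lehmann and Tanimoto \cite{LT} after a heuristic of Batyrev.
It discards the components that come from subvarieties or covers with large Fujita invariant, and predicts that the number of remaining components is eventually constant.
We prove it for every Fano manifold with $r>n/2+1$, in a form valid in all degrees (Theorem \ref{GMC}).

Apart from Theorem \ref{known}, components of spaces of rational curves have been determined for homogeneous spaces \cite{KP}, \cite{Tho}, toric varieties \cite{Bou}, del Pezzo surfaces \cite{Tes}, Fano threefolds \cite{BLRT}, \cite{BJ}, cubic hypersurfaces \cite{CS}, and general hypersurfaces \cite{HRS}, \cite{RY}.
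For an arbitrary smooth hypersurface of degree $e\ge3$ in $\PP^N$, the circle method gives irreducibility in all degrees when $N$ is exponentially large in $e$ (see \cite{BV}, \cite{BS}, and \cite{BVY} for complete intersections).
Beheshti and Riedl \cite{BR} obtain it in degree $d$ when $N\ge (d+1)e-d$.
For comparison, the hypotheses of Theorems \ref{mainA} and \ref{mainB} read $N\ge 2e$ and $N\ge e(e-1)$ in this case.

Section 2 introduces quasi-maps and their degenerations.
Section 3, the core of the paper, treats lines through a fixed point.
Theorems \ref{mainA} and \ref{mainB} are deduced in Section 4, and Geometric Manin's Conjecture in Section 5.

\section{Quasi-maps}
In this section $X$ is a smooth projective variety of dimension $n$ over any algebraically closed field $k$, and $-K_X=rH$ with $H$ ample and $r\ge1$.

Put $M_d=\Hom(\PP^1,X,d)$, and write $\ev_t\colon M_d\to X$ for evaluation at $t\in\PP^1$.
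Let $F_d\subset M_d$ be the open subscheme of free maps, that is, of maps $f$ with $f^*T_X$ globally generated.
For $d=0$ we have $F_0=M_0=X$.
We use the following facts from \cite[II.1.7, II.3.5.4, II.3.10, II.3.11]{Kol}.
\begin{itemize}
\item Each component of $M_d$ has dimension at least $rd+n$. If $\dim M_d=rd+n$, then $M_d$ is a local complete intersection.
\item The maps $\ev_t\colon F_d\to X$ are smooth of relative dimension $rd$.
\item In characteristic $0$, for each $d$ there is a dense open $X^\circ\subset X$ such that every map of degree at most $d$ whose image meets $X^\circ$ is free.
\end{itemize}
In particular, in characteristic $0$ the dominant components of $M_d$ are the closures of the connected components of $F_d$.

Let $R=\bigoplus_{m\ge0}H^0(X,mH)$ and $V=\Spec R$.
The cone $V$ has dimension $n+1$, and $V\setminus\{0\}\to X$ is a $\Gm$-torsor.
Fix homogeneous generators $z_\nu$ of $R$, of degrees $m_\nu>0$.

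\begin{dfn}[cf.\ \cite{CKM}]
A quasi-map of degree $d$ is a homomorphism of graded algebras
\[f\colon R\longrightarrow\bigoplus_{m\ge0}H^0(\PP^1,\cO(md)).\]
Equivalently, it is a tuple of polynomials $z_\nu(t)$ of degrees at most $m_\nu d$ satisfying the relations of $R$.
Quasi-maps of degree $d$ form an affine scheme $Q_d$ of finite type.
\end{dfn}

For $s\in\Aff^1$ we set $f(s)=(z_\nu(s))\in V$.
The coefficients of $t^{m_\nu d}$ define $f(\infty)\in V$.
A point of $\PP^1$ at which $f$ takes the value $0$ is a base point.
The quasi-maps without base points form an open subscheme of $Q_d$, which is a $\Gm$-torsor over $M_d$.
For $u\in H^0(\PP^1,\cO(j))$ and $g\in Q_{d-j}$, we define $u\cdot g\in Q_d$ by $z_\nu\mapsto u^{m_\nu}g(z_\nu)$.

\begin{lem}\label{basic}
\begin{enumerate}[(1)]
\item Every nonzero $f\in Q_d$ has the form $u\cdot g$, where $g$ has no base points. The section $u$ is unique up to a scalar.
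\item The map $Q_1\to V\times V$, $f\mapsto(f(0),f(\infty))$, is finite.
\item Each fiber of $(\ev_0,\ev_\infty)\colon M_1\to X\times X$ is a finite union of orbits under the reparametrizations $t\mapsto\lambda t$.
\end{enumerate}
\end{lem}
\begin{proof}
The rational map $\PP^1\dashrightarrow X$ defined by $f$ extends to a morphism, which lifts Zariski locally to a map $g$ to $V\setminus\{0\}$.
Locally $f=u\cdot g$ for a rational function $u$.
At each point some $g(z_\nu)$ is a unit, so $u^{m_\nu}$, and hence $u$, is regular.
These local functions define an effective divisor on $\PP^1$, which proves (1).

By (1), a nonzero element of $Q_1$ has at most one base point.
So the map in (2) is a morphism of affine cones for which the preimage of the vertex is the vertex. Hence it is finite.

For (3), fix lifts $v,w\in V$ of two points of $X$.
After a reparametrization $t\mapsto\lambda t$, any member of the fiber lifts to a quasi-map with values $v$ at $0$ and $w$ at $\infty$. Now apply (2).
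\end{proof}

We next degenerate the source.
Fix a decomposition $d=d_1+\dots+d_l$ into positive integers, and put
\[w_m(i)=\sum_{a=1}^{l-1}\max\{0,\ i-m(d_1+\dots+d_a)\}\qquad(0\le i\le md).\]
Let $A_m\subset k[\tau,t]$ be the free $k[\tau]$-module with basis $\tau^{w_m(i)}t^i$, $0\le i\le md$.
By convexity, $A=\bigoplus A_m$ is a graded $k[\tau]$-algebra.
The family $\mathcal{C}=\Proj A\to\Aff^1$ is the standard toric degeneration of the rational normal curve of degree $d$ to a chain of rational normal curves of degrees $d_1,\dots,d_l$.
We have $A_m=H^0(\mathcal{C},\cO(m))$, compatibly with base change.

Let $\cQ\to\Aff^1$ be the scheme whose points in a $k[\tau]$-algebra $K$ are the graded homomorphisms $R\to A\otimes_{k[\tau]}K$.
It is affine, with coordinates $\tau$ and $x_{\nu,i}$, where
\[z_\nu(t)=\sum_{i=0}^{m_\nu d}x_{\nu,i}\,\tau^{w_{m_\nu}(i)}t^i.\]
Over $\tau\neq0$ it is $Q_d\times\Gm$.
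Its fiber over $\tau=0$ is
\[\cQ_0=Q_{d_1}\times_V\dots\times_VQ_{d_l}=\{(f_1,\dots,f_l)\mid f_a(\infty)=f_{a+1}(0)\}.\]
For a component $M$ of $M_d$, let $\hat M\subset Q_d$ be the $\Gm$-torsor over $M$.
We write $\cM\subset\cQ$ for the reduced closure of $\hat M\times\Gm$.

\begin{lem}\label{degeneration}
\begin{enumerate}[(1)]
\item The variety $\cM$ is an irreducible component of $\cQ$, and it determines $M$. The intersection $\cM\cap\cQ_0$ is nonempty of pure dimension $\dim M+1$.
\item Suppose that $(f_1,\dots,f_l)\in\cQ_0$ has no base points and that every $f_a$ defines a free map. Then $\cQ\to\Aff^1$ is smooth at this point.
\end{enumerate}
\end{lem}
\begin{proof}
The locus where $\tau\ne0$ and there is no base point is open in $\cQ$, and $\hat M\times\Gm$ is one of its components.
Since $\hat M$ is invariant under scaling, $\cM$ contains $\{0\}\times\Aff^1$.
So $\tau$ is a nonzero nonunit on $\cM$, and (1) follows from Krull's theorem.

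Near the point in (2), $\cQ$ is a $\Gm$-torsor over the relative scheme of morphisms from $\mathcal{C}/\Aff^1$ to $X$.
The pullback of $T_X$ to the chain is globally generated on every component, so its $H^1$ vanishes. This proves (2).
\end{proof}

\section{Lines through a fixed point}
We return to a complex Fano manifold $X$, and assume in this section that $r\ge c+2$.
This means that $2r\ge n+3$; in particular $r\ge3$.
By Mori's theorem \cite[V.1.6]{Kol}, every point of $X$ lies on a rational curve of anticanonical degree at most $n+1<2r$.
Such a curve is a line, so $F_1\neq\emptyset$.
Define the closed subset
\[J=\{f\in M_1\mid\dim_f\ev_0^{-1}(f(0))>r\}.\]
Our goal is the following theorem.

\begin{thm}\label{line}
\begin{enumerate}[(1)]
\item The general fiber of $\ev_0\colon M_1\to X$ is irreducible.
\item If $c\ge2$ and $r\ge c^2$, then $\dim J<2r$.
\end{enumerate}
\end{thm}

\subsection{Proof of Theorem \ref{line}: the general fiber}
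We need the following form of Grothendieck's connectedness theorem.

\begin{lem}\label{connected}
Let $N$ be a normal variety and let $D\subset N$ be the zero set of a nonzero regular function.
If $D$ is connected and $E\subset D$ is closed of codimension at least $2$ in $D$, then $D\setminus E$ is connected.
\end{lem}
\begin{proof}
Otherwise $D=D_1\cup D_2$, where the $D_i$ are nonempty unions of components and $D_1\cap D_2\subset E$.
Choose a closed point of $D_1\cap D_2$.
The completed local ring of $N$ at this point is a domain of dimension $\delta=\dim N$.
By \cite[XIII, Th\'eor\`eme 2.1]{SGA2}, a hypersurface in its spectrum cannot be disconnected by removing a closed subset of dimension less than $\delta-2$.
But $D_1\cap D_2$ is such a subset.
\end{proof}

Let $d=d_1+d_2$ with $d_1,d_2\ge1$.
A point of the smooth scheme $F_{d_1}\times_XF_{d_2}$ defines a stable map with two free components.
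This stable map is unobstructed.
So it lies on a unique component of the Kontsevich stack $\overline{\mathcal{M}}_{0,0}(X,d)$, and it can be smoothed to a free curve.
We obtain a map between sets of connected components
\[\sigma\colon\pi_0(F_{d_1}\times_XF_{d_2})\longrightarrow\pi_0(F_d).\]
Since $\mathrm{PGL}_2$ is connected, it does not matter which points of the two copies of $\PP^1$ are used to form the fiber product.

\begin{prop}[Unique breaking]\label{unique}
The map $\sigma$ is bijective.
\end{prop}
\begin{proof}
Let $M$ be a dominant component of $M_d$, and form $\cM\subset\cQ$ for the decomposition $d=d_1+d_2$.
The two end points define a morphism
\[\epsilon\colon\cQ\to V\times V,\qquad\epsilon=\bigl((x_{\nu,0}),(x_{\nu,m_\nu d})\bigr).\]
Let $V^\circ\subset V\setminus\{0\}$ be the preimage of $X^\circ$, and put $\cQ^\circ=\epsilon^{-1}(V^\circ\times V^\circ)$.
Since $M$ is dominant, $\cM\cap\cQ^\circ$ is nonempty.
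Let $N$ be its normalization and let $D=\{\tau=0\}\subset N$.

\begin{claim}\label{Dconn}
$D$ is nonempty and connected, of pure dimension $rd+n+1$.
\end{claim}
\begin{proof}
Let $\lambda\in\Gm$ act on $Q_d\times\Gm$ by $(f(t),\tau)\mapsto(f(\lambda^{d_2}t),\lambda^d\tau)$.
This action preserves $\hat M\times\Gm$.
The coordinate $\tau$ has weight $d>0$, and $x_{\nu,i}$ has weight
\[d_2i-d\,w_{m_\nu}(i)=\min\{d_2i,\ d_1(m_\nu d-i)\}\ge0.\]
Hence the action extends to $\cM$, the map $\epsilon$ is invariant, and the coordinate ring of $\cM$ is nonnegatively graded.
The same holds for its integral closure $S$.

The fixed locus of $\Spec S$ is $\Spec S_0$, which is irreducible and contained in $\{\tau=0\}$.
Every orbit has a limit in it as $\lambda\to0$.
Since $\epsilon$ is invariant, the limit of a point of $N$ lies in $N$.
Thus $N\cap\Spec S_0$ is a nonempty irreducible subset of $D$, and each point of $D$ is joined to it by an orbit closure inside $D$.
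The dimension is given by Lemma \ref{degeneration}.
\end{proof}

\begin{claim}\label{codim2}
The locus of pairs $(f_1,f_2)\in\cQ_0\cap\cQ^\circ$ having a base point has dimension at most $rd+n-1$.
\end{claim}
\begin{proof}
Write $f_a=u_a\cdot g_a$ as in Lemma \ref{basic}.
The map to $X$ defined by $g_a$ meets $X^\circ$, so it is free.

Suppose that the node is not a base point, and let $j=\deg u_1+\deg u_2\ge1$.
The two maps to $X$ agree at the node, so they move in dimension at most $r(d-j)+n$.
The base points and a common scalar contribute $j+1$ parameters.
The total is
\[rd+n+1-(r-1)j\le rd+n-1.\]

Suppose that the node is a base point.
Removing it once from each $f_a$ leaves a nonzero quasi-map of degree $d_a-1$ whose associated map is free.
Those with a base divisor of degree $j$ move in dimension at most $r(d_a-1-j)+n+j+1\le r(d_a-1)+n+1$.
The total is at most
\[r(d-2)+2(n+1)\le rd+n-1,\]
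because $2r\ge n+3$.
\end{proof}

Let $G\subset\cQ_0\cap\cQ^\circ$ be the locus without base points.
It is a $\Gm$-torsor over a dense open subset of $F_{d_1}\times_XF_{d_2}$.
By Lemma \ref{degeneration}, $\cQ$ is smooth along $G$.
So $\cM$ coincides with $\cQ$ near every point of $\cM\cap G$, and the normalization map is an isomorphism there.
It follows that $\cM\cap G$ is a union of connected components of $G$.
These are exactly the components that correspond to $\sigma^{-1}(M)$, since a deformation in $\cQ$ to $\tau\ne0$ smooths the stable map.

By Claims \ref{Dconn} and \ref{codim2}, $\cM\cap G$ is obtained from $D$ by removing a closed subset of codimension at least $2$.
It is therefore nonempty, and it is connected by Lemma \ref{connected}.
Hence $\sigma^{-1}(M)$ has exactly one element.
\end{proof}

\begin{proof}[Proof of Theorem \ref{line}.(1)]
Let $\ell,\ell'\in F_1$ satisfy $\ell(0)=\ell'(0)$.
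Attach $\ell$, a second copy of $\ell$, and $\ell'$ to three points of a contracted rational curve.
The resulting stable map of degree $3$ is unobstructed.
So it lies on a single component of $\overline{\mathcal{M}}_{0,0}(X,3)$, and its nodes can be smoothed independently.

Smooth the two nodes on the copies of $\ell$.
This gives a free curve in the component $\sigma(\ell,\ell)$, with a free line attached.
Alternatively, smooth the nodes on one copy of $\ell$ and on $\ell'$.
This gives a free curve in $\sigma(\ell,\ell')$, with a free line attached.
By Proposition \ref{unique} for $3=2+1$, the two configurations lie on the same component of $F_2\times_XF_1$.
Projecting to $F_2$ gives $\sigma(\ell,\ell)=\sigma(\ell,\ell')$.
By Proposition \ref{unique} for $2=1+1$, the points $(\ell,\ell)$ and $(\ell,\ell')$ lie on the same irreducible component of $F_1\times_XF_1$.

Over a suitable dense open subset $X'\subset X^\circ$, the smooth map $\ev_0\colon F_1\to X$ factors as a surjection with connected fibers onto a finite \'etale cover $T_1\to X'$.
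The diagonal of $T_1\times_{X'}T_1$ is open and closed.
So if $\ell(0)\in X'$, the previous paragraph shows that $\ell$ and $\ell'$ have the same image in $T_1$.
Thus $T_1=X'$, and the fibers of $\ev_0$ over $X'$ are smooth and connected.
\end{proof}

\subsection{Proof of Theorem \ref{line}: the special fibers}
From now on $c\ge2$.
For $x\in X$, let $Z_x$ be the fiber of $\overline{M}_{0,1}(X,1)\to X$ over $x$.
A one-pointed stable map of degree $1$ has irreducible domain and no automorphisms.
So $Z_x$ is a projective scheme carrying a universal $\PP^1$-bundle $U_x\to Z_x$, with a section $s_x$ and a morphism $\mu\colon U_x\to X$ that contracts $s_x$ to $x$.
By Lemma \ref{basic}.(3), $\mu$ is quasi-finite away from $s_x$.
For general $x$ we have $\dim Z_x=r-2$, so the cone $\mu(U_x)$ has codimension $c$ in $X$.

We need two lemmas.
The first ensures that these cones meet every subvariety of dimension at least $2c$.

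\begin{lem}\label{meet}
Let $Y_1,Y_2\subset X$ be closed subvarieties of codimensions $j_1,j_2$.
If $j_1+j_2<r$, then $Y_1\cap Y_2\ne\emptyset$.
\end{lem}
\begin{proof}
Suppose that they are disjoint, and let $\hat Y_1,\hat Y_2\subset V$ be their cones.
Choose $x\notin Y_1\cup Y_2$ such that all rational curves through $x$ are free, and choose a lift $v\in V$ of $x$.
Put $Q_d^v=\{f\in Q_d\mid f(\infty)=v\}$.
Its members with a base divisor of degree $j$ move in dimension at most $r(d-j)+j$.
Hence $\dim Q_d^v\le rd$ for all $d\ge0$.

Since $X$ is rationally connected, any three points lie on a rational curve \cite[V.2.13, IV.3.9]{Kol}.
So for some $d$ there is an element $h\in Q_d^v$ without base points such that $h(0)\in\hat Y_1$ and $h(1)\in\hat Y_2$.
Let $\Theta$ be a component of maximal dimension through $(h,1)$ of
\[\{(f,s)\in Q_d^v\times\Aff^1\mid f(0)\in\hat Y_1,\ f(s)\in\hat Y_2\}.\]
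The scheme $Q_d^v$ is smooth of dimension $rd$ at $h$, and $V$ is smooth at $h(0)$ and $h(1)$.
Therefore $\dim\Theta\ge rd+1-j_1-j_2$.

The $\Gm$-action $(z_\nu(t),s)\mapsto(\lambda^{m_\nu d}z_\nu(t/\lambda),\lambda s)$ preserves $\Theta$.
Every orbit has a limit in $\{s=0\}$ as $\lambda\to0$.
Thus $\Theta\cap\{s=0\}$ is nonempty, of dimension at least $rd-j_1-j_2>r(d-1)$.
On this set we have $f(0)\in\hat Y_1\cap\hat Y_2=\{0\}$, so $f=t\cdot g$ with $g\in Q_{d-1}^v$.
This contradicts $\dim Q^v_{d-1}\le r(d-1)$.
\end{proof}

Let $g\colon B\to X$ be a morphism from a variety, and let $L$ be a line bundle on $B$.
We call a homomorphism $\varphi\colon\bigwedge^jg^*T_X\to L$ \emph{conormal} if, at a general point $p\in B$, its contraction with every vector of $dg(T_pB)$ is zero.
For $j=0$ this is no condition.

\begin{lem}\label{conormal}
Let $B$ be a projective variety and let $g\colon B\to X$ be generically finite onto its image.
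Let $\varphi\colon\bigwedge^jg^*T_X\to g^*\cO(mH)$ be nonzero and conormal.
If $\dim B\ge(j+1)c$, then $m\ge j$.
\end{lem}
\begin{proof}
We use induction on $j$.
If $j=0$, then $g^*\cO(mH)$ has a nonzero section and $\dim B>0$, so $m\ge0$.

Let $j\ge1$.
Since $\varphi$ is nonzero and conormal, $g(B)\ne X$.
The codimension of $g(B)$ is at most $n-2c=r-1-c$.
By Lemma \ref{meet}, $g(B)$ meets $\mu(U_x)$ for general $x$.
Hence there is a component $W$ of
\[\{(p,f)\in B\times F_1\mid f(0)=g(p)\}\]
on which $(p,f)\mapsto f(\infty)$ is dominant.
This fiber product is smooth over $B$, so $W$ dominates $B$ and $\dim W=\dim B+r$.

Let $(p,f)\in W$ be general.
We claim that the contraction of $\varphi_p$ with $f'(0)$ is nonzero.
Write $f^*T_X=E\oplus\cO^{\oplus a}$ with $E$ ample, and let $E_0$ be the fiber of $E$ at $0$.
By generic smoothness of $W\to X$, every tangent vector at $f(\infty)$ is the value of a section of $f^*T_X$ whose value at $0$ lies in $dg(T_pB)$.
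Projecting to $\cO^{\oplus a}$, we get
\begin{equation}\label{transverse}
E_0+dg(T_pB)=T_{g(p)}X.
\end{equation}
Let $K\subset T_{g(p)}X$ be the subspace of vectors whose contraction with $\varphi_p$ vanishes.
It is a proper subspace containing $dg(T_pB)$.
If the claim failed, then $h'(0)\in K$ for all $h$ near $f$ in the smooth fiber $\{h\in F_1\mid h(0)=g(p)\}$.
The tangent space of this fiber at $f$ is the space of sections of $E$ vanishing at $0$.
The differential of $h\mapsto h'(0)$ sends such a section to its derivative at $0$, so its image is $E_0$.
We would get $E_0\subset K$, contrary to \eqref{transverse}.
The claim follows.

Put $x=f(\infty)$; this is a general point of $X$, so $x\notin g(B)$.
Take the component through $(p,f)$ of the fiber of $W\to X$ over $x$.
Map it to $B\times_XU_x$ by regarding $\infty$ as the marked point and $0$ as a point of the universal curve.
The fibers of this map are the one-dimensional orbits under $t\mapsto\lambda t$.
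The closure $B'$ of its image is therefore a projective variety with
\[\dim B'=\dim B+r-n-1=\dim B-c\ge jc.\]
The projection $B'\to B$ has finite fibers, and its image contains the general point $p$.
So the composite $g'\colon B'\to X$ is generically finite onto its image, and the pullback of $\varphi$ is conormal for $g'$.

On $U_x$, the line bundles $\mu^*\cO(H)$ and $T_{U_x/Z_x}(-s_x)$ have degree $1$ on the fibers and are trivial on $s_x$.
They are thus isomorphic, and $d\mu$ gives a homomorphism
\[\xi\colon\mu^*\cO(H)\longrightarrow\mu^*T_X.\]
Pull $\xi$ and $\varphi$ back to $B'$ and contract.
We obtain
\[\varphi'\colon{\textstyle\bigwedge^{j-1}}g'^*T_X\longrightarrow g'^*\cO((m-1)H).\]
It is nonzero by the claim, and it is conormal because $\varphi$ is alternating and conormal.
By induction $m-1\ge j-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{line}.(2)]
Suppose that $J$ has a component $\Gamma$ with $\dim\Gamma\ge2r$.
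Through a general $f\in\Gamma$ there passes a component of $\ev_0^{-1}(f(0))$ of dimension greater than $r$.
It lies in $J$, hence in $\Gamma$.
So the general fiber of $\Gamma\to\ev_0(\Gamma)$ has dimension at least $r+1$.

Let $\tilde\Gamma$ be the closure in $M_1$ of the set of all reparametrizations of members of $\Gamma$.
Let $Y\subset X$ be the closed subvariety swept out by these lines, and let $j$ be its codimension.
Lemma \ref{basic}.(3) gives $2r\le2(n-j)+1$, so $j\le c-1$.

Let $\rho$ be the dimension of the general fiber of $\ev_0\colon\tilde\Gamma\to Y$.
If $\tilde\Gamma=\Gamma$, then $\rho\ge r+1$.
Otherwise $\dim\tilde\Gamma\ge2r+1$, and $\rho\ge2r+1-(n-j)$.
In both cases $\rho\ge r-c+j+2$.
Since $r\ge c^2\ge(j+1)(c-1)+c$, we conclude that
\begin{equation}\label{big}
\rho-1\ge(j+1)c.
\end{equation}

For $f\in\tilde\Gamma$ whose image meets the smooth locus $Y_{\mathrm{sm}}$, let $\cT_f\subset f^*T_X$ be the subbundle that agrees with $f^*T_Y$ over $Y_{\mathrm{sm}}$.
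Every first order deformation of $f$ in $\tilde\Gamma$ is a section of $\cT_f$.
For general $f$, generic smoothness of $\PP^1\times\tilde\Gamma\to Y$ shows that $\cT_f$ is generically globally generated, hence nef.

\begin{claim}\label{degree}
For general $f\in\tilde\Gamma$ we have $\deg\cT_f\le r-j$.
\end{claim}
\begin{proof}
Let $y\in Y_{\mathrm{sm}}$ be general.
A component of the fiber of $\tilde\Gamma$ over $y$ has an image of dimension $\rho-2$ in $Z_y$.
Let $Z$ be a resolution of the closure of this image, and let $B\to Z$ be the pullback of $U_y$.
Then $B$ is smooth and projective of dimension $\rho-1$, and the natural map $g\colon B\to Y\subset X$ is generically finite onto its image.

Over $g^{-1}(Y_{\mathrm{sm}})$, the determinant of the conormal bundle of $Y$ gives a line subbundle of $g^*\Omega_X^j$.
Since $B$ is smooth, it extends to a saturated invertible subsheaf $L\subset g^*\Omega^j_X$.
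This is a subbundle outside codimension $2$, and so along a general fiber of $B\to Z$.
Thus $L$ has degree $-m$ on the fibers, where $m=r-\deg\cT_f$.
Moreover $L$ is trivial on the section contracted to $y$, because $y\in Y_{\mathrm{sm}}$.
Hence $L\cong g^*\cO(-mH)$.

The inclusion of $L$ is then a nonzero conormal homomorphism $\bigwedge^jg^*T_X\to g^*\cO(mH)$.
By \eqref{big} and Lemma \ref{conormal}, $m\ge j$.
\end{proof}

Nefness and the degree of $\cT_f$ are invariant under reparametrization.
So $\cT_f$ is nef of degree at most $r-j$ also for general $f\in\Gamma$.
The tangent space at $f$ to the fiber of $\ev_0|_\Gamma$ consists of sections of $\cT_f$ vanishing at $0$.
Its dimension is at most
\[h^0(\cT_f(-1))=\deg\cT_f\le r.\]
But this fiber has dimension at least $r+1$, a contradiction.
\end{proof}

\section{Rational curves of arbitrary degree}

\begin{proof}[Proof of Theorem \ref{mainA}]
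By Theorem \ref{line}.(1), the smooth map $F_1\to X$ has irreducible general fibers, so $F_1$ is irreducible.
Suppose that $F_{d-1}$ is irreducible.
Then $F_{d-1}\times_XF_1$ is smooth over $F_{d-1}$ with irreducible general fibers, so it is irreducible.
By Proposition \ref{unique}, so is $F_d$.

Over a dense open $X'\subset X$, factor $\ev_0\colon F_d\to X$ as a surjection with connected fibers onto a finite \'etale cover $T_d\to X'$.
The cover $T_d$ is irreducible.
The map $F_1\to F_d$, $f(t)\mapsto f(t^d)$, commutes with $\ev_0$.
Since $F_1\to X$ has connected general fibers, it induces a rational section of $T_d\to X'$.
Hence $T_d=X'$, and the general fiber of $\ev_0$ is irreducible.
\end{proof}

For Theorem \ref{mainB} we degenerate to chains of lines in one step.
This argument works in any characteristic.

\begin{prop}\label{criterion}
Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field, with $-K_X=rH$, $H$ ample and $2r\ge n+3$.
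Assume the following.
\begin{enumerate}[(i)]
\item There is a dense open $X^\circ\subset X$ such that all lines meeting $X^\circ$ are free, and the fibers of $\ev_0\colon M_1\to X$ over $X^\circ$ are nonempty and irreducible.
\item The locus $J\subset M_1$, defined as in Section 3, has dimension less than $2r$.
\end{enumerate}
Then $M_d$ is an integral local complete intersection of dimension $rd+n$ for every $d\ge1$.
\end{prop}
\begin{proof}
We begin with an estimate for a single link of a chain.

\begin{claim}\label{link}
Let $\Gamma\subset Q_1$ be a closed subvariety.
Let $\delta$ and $\delta'$ be the dimensions of its images in $V$ under evaluation at $0$ and at $\infty$.
Then
\[\dim\Gamma\le r+\frac{\delta+\delta'}2.\]
If equality holds and $\delta=n+1$, then $\delta'=n+1$, and the general member of $\Gamma$ has no base point and defines a free line.
\end{claim}
\begin{proof}
Let $\Sigma\subset Q_1$ be the union of three sets: the locus with base points, the preimage of $J$, and the preimage of the translate of $J$ by $t\mapsto1/t$.
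The first has dimension $n+2\le2r$, so $\dim\Sigma\le2r$ by (ii).
If $\Gamma\subset\Sigma$, then Lemma \ref{basic}.(2) gives $\dim\Gamma\le\min\{2r,\delta+\delta'\}$.
Otherwise both evaluations on $\Gamma$ have general fibers of dimension at most $r$, so $\dim\Gamma\le r+\min\{\delta,\delta'\}$.
Each bound implies the stated inequality.

Suppose that equality holds and $\delta=n+1$, so that $\dim\Gamma\ge n+2+\delta'/2$.
If all members of $\Gamma$ had base points, we would get $\delta'=0$, and then $\dim\Gamma\le\delta+\delta'=n+1$, which is absurd.
So the general member defines a line, and this line is free by (i).
Hence $\dim\Gamma\le r+\delta'$, which forces $\delta'=n+1$.
\end{proof}

Form $\cQ$ for the decomposition $d=1+\dots+1$, and let $\Lambda\subset\cQ_0$ be a closed subvariety.
Let $\Gamma_a\subset Q_1$ be the closure of its $a$-th projection.
Let $\delta_0,\dots,\delta_d$ be the dimensions of its images in $V$ under evaluation at the first end point, the successive nodes, and the last end point.
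Adding the links one at a time and using Claim \ref{link}, we find
\[\dim\Lambda\le\delta_0+\sum_{a=1}^d(\dim\Gamma_a-\delta_{a-1})\le rd+\frac{\delta_0+\delta_d}2\le rd+n+1.\]
Suppose that $\dim\Lambda=rd+n+1$.
Then $\delta_0=n+1$, and equality holds in Claim \ref{link} for every $\Gamma_a$.
By induction on $a$, the general point of $\Lambda$ is a chain of free lines without base points.

Such chains form a $\Gm$-torsor over $F_1\times_X\dots\times_XF_1$.
By (i) this torsor is irreducible of dimension $rd+n+1$.
Its closure $\Lambda_0$ is therefore the only closed subvariety of $\cQ_0$ of dimension at least $rd+n+1$.
By Lemma \ref{degeneration}.(2), $\cQ\to\Aff^1$ is smooth at a general point of $\Lambda_0$.
In particular $M_d$ is nonempty.

Let $M$ be any component of $M_d$.
Then $\cM\cap\cQ_0$ is nonempty of pure dimension $\dim M+1\ge rd+n+1$.
Hence it equals $\Lambda_0$, and $\dim M=rd+n$.
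Only one component of $\cQ$ passes through a smooth point, and $\cQ$ is generically reduced along that component.
So $M$ is the only component of $M_d$, and $M_d$ is generically reduced.
Since $M_d$ has the expected dimension, it is a local complete intersection, and hence it is reduced.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainB}]
For $c\ge2$ we have $c^2\ge c+2$.
So Theorem \ref{line} verifies the hypotheses of Proposition \ref{criterion}.
\end{proof}

\begin{cor}\label{modp}
Let $X$ be as in Theorem \ref{mainB}, and choose a model of $(X,H)$ over a finitely generated subring $S\subset\mathbb{C}$.
There is a dense open subset of $\Spec S$ such that, for every geometric point $s$ of it and every $d\ge1$, the scheme $\Hom(\PP^1,X_s,d)$ is integral of dimension $rd+n$.
\end{cor}
\begin{proof}
The hypotheses of Proposition \ref{criterion} involve only $(X,H)$ and the finite type scheme $M_1$ with its evaluation map and its non-free locus.
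Images, fiber dimensions and geometric irreducibility of fibers are constructible.
So the hypotheses, which hold over the generic point of $\Spec S$, hold over a dense open subset.
\end{proof}

\begin{rem}\label{kontsevich}
Theorem \ref{mainB} does not extend to $\overline{M}_{0,0}(X,d)$; compare \cite[Theorem 1.7]{JO}.
The Fermat quartic $n$-fold has points through which the lines move in dimension $n-2$.
Attaching $d$ such lines to a contracted component gives a family of dimension $d(n-1)-3$.
This exceeds the expected dimension $d(n-2)+n-3$ when $d>n$.
\end{rem}

\section{Geometric Manin's Conjecture}
We follow the formulation in \cite{Tan}.
For a projective manifold $Y$ with a nef and big divisor $L$, the Fujita invariant is
\[a(Y,L)=\inf\{t\in\mathbb{R}\mid K_Y+tL\text{ is pseudo-effective}\}.\]
For singular $Y$ it is computed on a resolution.
We have $a(X,-K_X)=1$.
If $\pi\colon Y\to X$ is dominant and generically finite, the ramification formula gives $a(Y,-\pi^*K_X)\le1$.
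Such a morphism is an $a$-cover if equality holds and $\deg\pi\ge2$.

\begin{dfn}[\cite{Tan} Definition 4.3]
Let $\pi\colon Y\to X$ be a morphism from a projective manifold that is generically finite onto its image.
It is breaking in each of the following cases:
\begin{enumerate}[(i)]
\item $a(Y,-\pi^*K_X)>1$;
\item $\pi$ is an $a$-cover and $K_Y-\pi^*K_X$ has positive Iitaka dimension;
\item $\pi$ is an $a$-cover and $\pi_*$ is not injective on the nef curve classes orthogonal to $K_Y-\pi^*K_X$.
\end{enumerate}
A component of $\Hom(\PP^1,X)$ is accumulating if, for some breaking $\pi$, a component of $\Hom(\PP^1,Y)$ maps to it dominantly and generically finitely.
The other components are the Manin components.
\end{dfn}

\begin{conj}[Geometric Manin's Conjecture, \cite{LT}, \cite{Tan}]
There are an integer $m\ge1$ and a translate of the nef cone of curves of $X$ such that every integral class in this translate is represented by exactly $m$ Manin components.
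\end{conj}

The next lemma is an instance of the Lefschetz property for families of curves studied by Koll\'ar \cite{KolL}.
We include the short argument.
Recall that $X$ has Picard rank $1$ when $r>n/2+1$, by Wi\'sniewski's theorem \cite{Wis}.

\begin{lem}\label{nolift}
Suppose that $r>n/2+1$.
Let $\pi\colon Y\to X$ be a dominant generically finite morphism of degree at least $2$ from a projective variety.
Then for every $d\ge1$, a general $f\in F_d$ does not lift to $Y$.
\end{lem}
\begin{proof}
Choose a reduced divisor $\Delta\subset X$ such that $\pi$ is finite and \'etale over $X^*=X\setminus\Delta$.
The map $\PP^1\times F_d\to X$ is smooth, and $X$ has Picard rank $1$.
So a general $f$ meets $\Delta$ transversally at smooth points, and it meets every component of $\Delta$.
Over a dense open subset $F^*\subset F_d$, the space
\[\mathcal{U}=\{(t,f)\in\PP^1\times F^*\mid f(t)\in X^*\}\]
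is a topological fiber bundle with fiber $f^{-1}(X^*)$.

By Theorem \ref{mainA}, the map $\mathcal{U}\to X^*$ has connected general fibers, so it is surjective on fundamental groups.
The image of $\pi_1(f^{-1}(X^*))$ is normal in $\pi_1(\mathcal{U})$.
Its image in $\pi_1(X^*)$ is therefore normal, and it contains a meridian of each component of $\Delta$.
Since $X$ is simply connected, this image is all of $\pi_1(X^*)$.
Hence the pullback of $\pi$ to $f^{-1}(X^*)$ is a connected cover of degree at least $2$, and it has no section.
\end{proof}

\begin{thm}\label{GMC}
Let $X$ be a Fano manifold of dimension $n\ge2$ and index $r>n/2+1$.
Then $\Hom(\PP^1,X,d)$ has exactly one Manin component for every $d\ge1$.
In particular, Geometric Manin's Conjecture holds for $X$ with $m=1$.
\end{thm}
\begin{proof}
A non-dominant component sweeps out a subvariety $Y$ with $a(Y,-K_X|_Y)>1$ by \cite[Proposition 4.2]{LT}.
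Its general member lifts uniquely to a resolution of $Y$, so the component is accumulating.

By Theorem \ref{mainA} there is exactly one dominant component.
If it were accumulating, the breaking morphism would be dominant, and hence an $a$-cover.
This is excluded by Lemma \ref{nolift}.
Finally, $X$ has Picard rank $1$ and contains a line, so the nonzero nef integral curve classes are indexed by $d\ge1$.
\end{proof}

\begin{rem}
Jovinelly, Lehmann and Riedl \cite[Theorem 1.8]{JLR} show that all components of $\Hom(\PP^1,X)$ have the expected dimension if and only if $a(Y,-K_X|_Y)\le1$ for every proper subvariety $Y$.
So Theorem \ref{mainB} also shows that a Fano manifold with $c\ge2$ and $r\ge c^2$ has no subvariety of larger Fujita invariant.
\end{rem}

\begin{thebibliography}{BLRT}
\bibitem[BLRT]{BLRT} R.~Beheshti, B.~Lehmann, E.~Riedl and S.~Tanimoto, \emph{Moduli spaces of rational curves on Fano threefolds}, Adv. Math. \textbf{408} (2022), 108557.
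\bibitem[BR]{BR} R.~Beheshti and E.~Riedl, \emph{Linear subspaces of hypersurfaces}, Duke Math. J. \textbf{170} (2021); arXiv:1903.02481.
\bibitem[Bou]{Bou} D.~Bourqui, \emph{Algebraic points, non-anticanonical heights and the Severi problem on toric varieties}, Proc. Lond. Math. Soc. \textbf{113} (2016), 474--514.
\bibitem[BS]{BS} T.~Browning and W.~Sawin, \emph{Free rational curves on low degree hypersurfaces and the circle method}, Algebra Number Theory \textbf{17} (2023).
\bibitem[BV]{BV} T.~Browning and P.~Vishe, \emph{Rational curves on smooth hypersurfaces of low degree}, Algebra Number Theory \textbf{11} (2017), 1657--1675.
\bibitem[BVY]{BVY} T.~Browning, P.~Vishe and S.~Yamagishi, \emph{Rational curves on complete intersections and the circle method}, arXiv:2404.11123.
\bibitem[BJ]{BJ} A.~Burke and E.~Jovinelly, \emph{Geometric Manin's Conjecture for Fano 3-folds}, arXiv:2209.05517.
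\bibitem[CKM]{CKM} I.~Ciocan-Fontanine, B.~Kim and D.~Maulik, \emph{Stable quasimaps to GIT quotients}, J. Geom. Phys. \textbf{75} (2014), 17--47.
\bibitem[CS]{CS} I.~Coskun and J.~Starr, \emph{Rational curves on smooth cubic hypersurfaces}, Int. Math. Res. Not. (2009), no.~24, 4626--4641.
\bibitem[SGA2]{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.
\bibitem[HRS]{HRS} J.~Harris, M.~Roth and J.~Starr, \emph{Rational curves on hypersurfaces of low degree}, J. Reine Angew. Math. \textbf{571} (2004), 73--106.
\bibitem[JLR]{JLR} E.~Jovinelly, B.~Lehmann and E.~Riedl, \emph{Finding large families of rational curves through Bend-and-Break}, arXiv:2608.27696.
\bibitem[JO]{JO} E.~Jovinelly and F.~Okamura, \emph{Rational curves on coindex 3 Fano varieties}, arXiv:2409.00834.
\bibitem[KS]{KS} M.~Kalkbrener and B.~Sturmfels, \emph{Initial complexes of prime ideals}, Adv. Math. \textbf{116} (1995), 365--376.
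\bibitem[KP]{KP} B.~Kim and R.~Pandharipande, \emph{The connectedness of the moduli space of maps to homogeneous spaces}, Symplectic geometry and mirror symmetry (Seoul, 2000), World Scientific, 2001, 187--201.
\bibitem[Ko1]{Kol} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
\bibitem[Ko2]{KolL} J.~Koll\'ar, \emph{The Lefschetz property for families of curves}, Contemp. Math. \textbf{654}, Amer. Math. Soc., 2015.
\bibitem[LT]{LT} B.~Lehmann and S.~Tanimoto, \emph{Geometric Manin's conjecture and rational curves}, Compos. Math. \textbf{155} (2019), 833--862.
\bibitem[Oka]{Oka} F.~Okamura, \emph{The irreducibility of the spaces of rational curves on del Pezzo manifolds}, arXiv:2210.08924.
\bibitem[RY]{RY} E.~Riedl and D.~Yang, \emph{Kontsevich spaces of rational curves on Fano hypersurfaces}, J. Reine Angew. Math. \textbf{748} (2019), 207--225.
\bibitem[SS]{SS} F.~Sottile and B.~Sturmfels, \emph{A sagbi basis for the quantum Grassmannian}, J. Pure Appl. Algebra \textbf{158} (2001), 347--366.
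\bibitem[Tan]{Tan} S.~Tanimoto, \emph{An introduction to Geometric Manin's conjecture}, arXiv:2110.06660.
\bibitem[Tes]{Tes} D.~Testa, \emph{The irreducibility of the spaces of rational curves on del Pezzo surfaces}, J. Algebraic Geom. \textbf{18} (2009), 37--61.
\bibitem[Tho]{Tho} J.~F.~Thomsen, \emph{Irreducibility of $\overline{M}_{0,n}(G/P,\beta)$}, Internat. J. Math. \textbf{9} (1998), 367--376.
\bibitem[Wis]{Wis} J.~A.~Wi\'sniewski, \emph{On a conjecture of Mukai}, Manuscripta Math. \textbf{68} (1990), 135--141.
\bibitem[Yu]{Yu} C.~Yu, \emph{Dimensions of Fano schemes of lines on hypersurfaces}, arXiv:2610.38812.
\end{thebibliography}
\end{document}
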